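\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\newtheorem{Remark}[Lemma]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cK}{\mathcal K}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\Tan}{\operatorname{Tan}}

\begin{document}

\title{Toric Domains up to Symplectomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Delzant's theorem, and its extension to non-compact manifolds by Karshon and Lerman, classify symplectic toric manifolds up to equivariant symplectomorphism. We drop the equivariance for toric domains, that is, for bounded open invariant subsets of $\C^n$. In dimension four we prove that the open symplectic manifold alone determines the moment image: two star-shaped toric domains in $\C^2$ are symplectomorphic if and only if they agree up to exchanging the coordinates. The boundary of the moment image may be any finite union of $C^2$, convex and concave arcs subject to a Lipschitz condition. There is no genericity hypothesis, and the symplectomorphism need not extend to the boundary. The main step is to show that linking numbers of closed characteristics survive a symplectomorphism of interiors. In every dimension above four the statement fails: there is a convex domain with smooth boundary that is symplectomorphic to a continuum of inequivalent convex toric domains.
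\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Delzant \cite{De}, a compact connected symplectic toric manifold is determined by its moment image up to \emph{equivariant} symplectomorphism. Karshon and Lerman \cite{KL} found the corresponding classification of non-compact symplectic toric manifolds. Neither theorem says when two toric manifolds are isomorphic merely as symplectic manifolds. A closed symplectic manifold can carry several toric structures, but only finitely many \cite{KKP,McD}. The proofs of finiteness rest on cohomology, and so they say nothing about the most familiar non-compact examples, which are contractible.

The goal of this paper is to answer the question for these examples in dimension four, and to show that the answer changes in higher dimensions. Let $\mu(z)=(\pi|z_1|^2,\dots,\pi|z_n|^2)$ be the standard moment map on $\C^n$. A \emph{toric domain} is the preimage $X_\Omega=\mu^{-1}(\Omega)$ of a bounded, relatively open subset $\Omega$ of the orthant $\R^n_{\geq0}$. All toric domains in this paper are open and contain the origin. Two of them are isomorphic as toric manifolds, up to an automorphism of the torus, exactly when their moment images differ by a permutation of the coordinates.

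\begin{Definition}\label{def:regular}
For a continuous function $f\colon[0,1]\to(0,\infty)$, let $X_f\subset\C^2$ be the star-shaped toric domain whose moment image consists of the origin and the points $x\in\R^2_{\ge0}$ with
\[
(x_1+x_2)\,f\Big(\frac{x_2}{x_1+x_2}\Big)<1 .
\]
Exchanging the two coordinates replaces $f$ by $f^*(s):=f(1-s)$. We call $f$ \emph{piecewise regular} if it is Lipschitz and $[0,1]$ is a finite union of closed intervals, the \emph{pieces}, on each of which $f$ is $C^2$, or convex, or concave.
\end{Definition}

This class contains all toric domains in $\C^2$ whose boundary is smooth and transverse to the radial vector field. It contains all toric domains that are convex subsets of $\C^2$, with no assumption on the boundary. It also contains the concave toric domains that are not tangent to the axes, and the polygonal ones whose outer edges are transverse to the rays from the origin.

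Our classification is the following.

\begin{Theorem}\label{thm:main}
Let $f$ and $g$ be piecewise regular. Then the open symplectic manifolds $X_f$ and $X_g$ are symplectomorphic if and only if $g=f$ or $g=f^*$.
\end{Theorem}

Thus, within this class, symplectomorphic toric manifolds are equivariantly symplectomorphic, up to an automorphism of the torus. This is special to dimension four.

\begin{Theorem}\label{thm:high}
For every $n\ge3$ there is a family of toric domains $X_\sigma\subset\C^n$, indexed by the sequences $\sigma\in\{1,2\}^{\mathbb N}$, with the following properties.
\begin{enumerate}[$1.$]
\item Each $X_\sigma$ is convex and has smooth boundary.
\item All the $X_\sigma$ are symplectomorphic.
\item Their moment images are pairwise distinct.
\end{enumerate}
In particular, one bounded convex domain carries a continuum of toric structures, no two of which are isomorphic, even up to an automorphism of the torus.
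\end{Theorem}

The main difficulty in Theorem~\ref{thm:main} is the following. A closed characteristic on the boundary of $X_f$ corresponds to a line $\{px_1+qx_2=A\}$ tangent to the boundary of the moment image, where $p,q$ are integers and $A$ is the period. It is known that periods and indices can be read off from the interior. But the index is essentially $p+q$, and in the absence of genericity many different lines can share the same period and index. So one has to recover $p$ and $q$ separately, and consistently along the whole boundary.

Our proof proceeds as follows. A symplectomorphism places a hypersurface close to $\partial X_g$ inside a thin shell along $\partial X_f$. Holomorphic cylinders of small area cross this shell for every almost complex structure. Stretching the neck, we match closed characteristics of the first boundary with closed characteristics of the second. Positivity of intersections shows that the matching preserves linking numbers, which have the form $pq'$. Choosing the $p$'s and $q$'s to be distinct primes, we recover the tangent lines from these products. The moment image is then recovered from its tangent lines.

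The paper is organized as follows. In Section~\ref{sec:tangent} we fix notation and relate tangent lines to Reeb orbits. In Section~\ref{sec:match} we construct the matching. In Section~\ref{sec:recover} we deduce Theorem~\ref{thm:main}. Section~\ref{sec:high}, which is independent of the others, contains the proof of Theorem~\ref{thm:high}. The results on holomorphic curves that we quote are stated in Appendix~\ref{app}. We end this section with remarks on earlier work.

\begin{Remark}[earlier classifications]
Floer, Hofer and Wysocki \cite{FHW} classified open ellipsoids and open polydiscs up to symplectomorphism. The classification of products of a Lagrangian torus with a simply connected domain is due to Benci and Sikorav \cite{Sik}; it uses the fundamental group. The closest earlier result that we know is due to Hutchings \cite{Hgen}. Using barcodes in equivariant symplectic homology, he obtained the conclusion of Theorem~\ref{thm:main} for convex toric domains under a genericity hypothesis. We quote this result from memory and do not use it. In complex geometry, Sunada \cite{Su} proved that biholomorphic bounded Reinhardt domains are equivariantly biholomorphic, in every dimension. Theorems~\ref{thm:main} and~\ref{thm:high} show that the symplectic analogue depends on the dimension.
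\end{Remark}

\begin{Remark}[origin of the methods]
The question of what the interior of a domain knows about its boundary goes back to Eliashberg and Hofer \cite{EH}. The invariance of the action spectrum is due to Cieliebak, Floer, Hofer and Wysocki \cite{CFHW}. The use of holomorphic cylinders of small area to preserve the linking of periodic orbits is the idea behind the braid stability theorems of Alves and Meiwes \cite{AM} and Hutchings \cite{Hbr}. The pairing $L$ of Section~\ref{sec:tangent} appears in \cite{CGHHL}. Lemma~\ref{lem:gap} uses the slicing technique of Hutchings and Sullivan \cite{HS}. The symplectomorphisms in Theorem~\ref{thm:high} rotate reduced spheres, as in the method of symmetric probes \cite{ABM,Br}.
\end{Remark}

\begin{Remark}[what is not proved]
We do not know whether Theorem~\ref{thm:main} holds for all continuous $f$ and $g$. In higher dimensions we do not give a classification. In particular, the moment images in Theorem~\ref{thm:high} are not strictly convex, and we do not decide whether strictly convex moment images are rigid.
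\end{Remark}

\section{Tangent lines and Reeb orbits}\label{sec:tangent}

The purpose of this section is to single out the tangent lines that are stable under perturbation, and to translate them into Reeb orbits.

\medskip\noindent\textbf{Notation and conventions.}
We write $x_j=\pi|z_j|^2$ and $z_j=|z_j|e^{2\pi i\theta_j}$, and we put $\lambda=x_1d\theta_1+x_2d\theta_2$ and $s=x_2/(x_1+x_2)$. Let $f$ be piecewise regular. The outer boundary of the moment image of $X_f$ is the curve
\[
x(s)=(1-s,\,s)/f(s),\qquad 0\le s\le1 .
\]
We identify a vector $\nu\in\R^2$ with the affine function $\ell_\nu(s)=(1-s)\nu_1+s\nu_2$, whose \emph{slope} is $\nu_2-\nu_1$. Thus $\langle\nu,x(s)\rangle=\ell_\nu(s)/f(s)$. We call $\nu$ a \emph{tangent} of $f$, with \emph{contact point} $s$, if $\ell_\nu(s)=f(s)$ and the slope of $\nu$ lies between the one-sided derivatives of $f$ at $s$. The set $\Tan(f)\subset\R^2$ of all tangents is compact.

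\begin{Definition}
A \emph{bend} of $f$ consists of a closed interval $I\subset(0,1)$ and a non-empty open interval $\Sigma$ of slopes, of one of the following two kinds.
\begin{enumerate}[(a)]
\item The interval $I$ lies in a convex piece, or in a concave piece, or in a $C^2$ piece with $f''\ne0$ on $I$. The closure $\overline\Sigma$ lies strictly between the inward one-sided derivatives of $f$ at the two ends of $I$.
\item Two pieces meet at an interior point $s_0$ of $I$, and $\overline\Sigma$ lies strictly between the one-sided derivatives of $f$ at $s_0$. The interval $I$ is so short that no tangent at a point of $I\smallsetminus\{s_0\}$ is proportional to a tangent at $s_0$ with slope in $\overline\Sigma$.
\end{enumerate}
For $m\in\Sigma$ there is a unique tangent $\nu(m)$ of slope $m$ with a contact point in $I$. We write $\ell_{\nu(m)}(s)=c(m)+ms$, and we say that $\nu(m)$ \emph{belongs} to the bend. A \emph{rational normal} of the bend is a primitive vector $v\in\Z^2$ of the form $v=A\,\nu(m)$ with $A>0$. We call $A$ its \emph{period}.
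\end{Definition}

Replacing $\Sigma$ by a smaller open interval gives another bend.

\begin{Lemma}\label{lem:bend}
\begin{enumerate}[$1.$]
\item For each bend, the function $c$ is convex or concave. For all but countably many $m\in\Sigma$ the contact point $s(m)\in I$ is unique, and $c'(m)=-s(m)$. The directions of the vectors $\nu(m)$ fill an open interval.
\item The function $f$ is affine on every open interval that contains none of the points $s(m)$ of any bend.
\item There are a countable set of bends and a null set of slopes such that every tangent whose slope is outside the null set belongs to one of these bends.
\end{enumerate}
\end{Lemma}

\begin{proof}
In case (a), $c$ is up to sign the Legendre transform of $f|_I$. In case (b), $c(m)=f(s_0)-ms_0$. This gives the first two claims of (1). The third holds because $\nu=(c,c+m)$ satisfies $\det(\nu,\nu')=c-mc'=f(s(m))>0$ almost everywhere.

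For (2), note that $f$ has a bend at every corner, at every point of a $C^2$ piece where $f''\neq0$, and inside every subinterval of a convex or concave piece on which it is not affine. For (3), take the null set to consist of the one-sided derivatives at the ends of the pieces and the critical values of $f'$ on the $C^2$ pieces.
\end{proof}

Suppose now that $f$ is smooth. Then $\lambda$ restricts to a contact form on the three-sphere $Y_f=\partial X_f$. For $0<s<1$, the Reeb flow on the torus $T_s$ over $x(s)$ is linear, and its velocity is the tangent
\[
\nu_f(s)=\big(f(s)-sf'(s),\ f(s)+(1-s)f'(s)\big).
\]
So a closed orbit of period $A$ on $T_s$ has homology class $(p,q)=A\nu_f(s)\in\Z^2$. The torus $T_s$ is Morse--Bott when $f''(s)\ne0$. The only other closed orbits are the covers of the two \emph{axis orbits}, at $s=0$ and $s=1$. In all cases one coordinate of $A\nu_f(s)$ is a non-zero integer, so
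\begin{equation}\label{eq:minperiod}
A\ \ge\ 1/\max|\nu_f| .
\end{equation}

\begin{Definition}\label{def:L}
Let $\gamma$ and $\gamma'$ be closed Reeb orbits of a contact form on $S^3$. Suppose that they cover the simple orbits $\bar\gamma$ and $\bar\gamma'$ with multiplicities $d$ and $d'$. We set
\[
L(\gamma,\gamma')=\begin{cases}dd'\,\lk(\bar\gamma,\bar\gamma')&\text{if }\bar\gamma\ne\bar\gamma',\\ dd'\,\vartheta(\bar\gamma)&\text{if }\bar\gamma=\bar\gamma',\end{cases}
\]
where $\vartheta(\bar\gamma)\in\R$ is the rotation number of the linearized flow relative to the Seifert framing.
\end{Definition}

Let $\gamma\subset T_s$ and $\gamma'\subset T_{s'}$ be orbits on $Y_f$ of classes $(p,q)$ and $(p',q')$. Then
\begin{equation}\label{eq:link}
L(\gamma,\gamma')=p\,q'\qquad\text{if } s\le s'.
\end{equation}
Indeed, if $s<s'$, then in the complement of $\gamma'$ the orbit $\gamma$ is homologous to $p$ times the axis orbit $\{z_2=0\}$, which links $\gamma'$ exactly $q'$ times. Two distinct orbits on the same torus can be pushed apart in the $s$-direction. Finally, the linearized flow along an orbit preserves the tangent planes of its torus, so the rotation number is the linking number with a parallel orbit.

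We approximate a piecewise regular function by smooth ones as follows.

\begin{Lemma}\label{lem:approx}
Let $f$ be piecewise regular. For $i=1,\dots,N$, where $N\geq0$, let $v_i$ be a rational normal of a bend $(I_i,\Sigma_i)$, with period $A_i$. Then there is $\delta>0$ such that for every small $\eta>0$ there is a smooth function $f_0$ with $f<f_0<f+\eta$ and with the following properties.
\begin{enumerate}[$1.$]
\item Every tangent of $f_0$ lies within distance $\eta$ of $\Tan(f)$.
\item Every torus of closed orbits in $Y_{f_0}$ is Morse--Bott, and the two axis orbits have irrational rotation numbers.
\item For each $i$ there is exactly one $s_i\in I_i$ such that $T_{s_i}$ carries orbits of class $v_i$. Their period is within $\eta$ of $A_i$.
\item The curve $x(s)$ of $f_0$ satisfies $x_1,x_2\ge\delta$ on $I_i$, and $|\langle v_i,x(s)-x(s_i)\rangle|\ge\delta$ at both ends of $I_i$.
\end{enumerate}
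\end{Lemma}

\begin{proof}
On a $C^2$ piece, approximate $f$ in the $C^2$ norm. On a convex or concave piece, extend $f$ affinely beyond the ends, mollify, and add a small quadratic function, so that the second derivative is nowhere zero. Join consecutive pieces by very short arcs. At a corner, choose the arc so that its second derivative is non-zero except where its slope is very close to one of the one-sided derivatives of $f$. Then add a small constant. This gives the inequalities and (1).

Since $\det(\nu_{f_0},\nu_{f_0}')=f_0f_0''$, the direction of $\nu_{f_0}$ turns monotonically wherever $f_0''\ne0$. By the definition of a bend, it therefore passes through the direction of $v_i$ exactly once on $I_i$, and does so transversally. This gives (3). The values of $\langle v_i,x(s)\rangle$ for $f$ at the ends of $I_i$ differ from $A_i$, which gives (4), with $\delta$ independent of $\eta$.

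Finally, adding $\ell_w$ to $f_0$ translates $\nu_{f_0}$ by $w$. By Sard's theorem, for almost every $w$ all rational directions are regular values of the direction of $\nu_{f_0}+w$ and are not attained at $s=0$ or $s=1$. A small such $w$ gives (2) and preserves the other properties.
\end{proof}

\section{Matching tangent lines}\label{sec:match}

The purpose of this section is to prove the following statement, which is the only place where holomorphic curves are used.

\begin{Proposition}\label{prop:match}
Let $f$ and $g$ be piecewise regular, and let $\varphi\colon X_f\to X_g$ be a symplectomorphism. Let $v_i=(p_i,q_i)$, $i=1,\dots,N$, be pairwise non-proportional rational normals of bends of $f$, with periods $A_i$. Then, after renumbering, there are
\begin{itemize}
\item a subset $S\subset\{1,\dots,N\}$ that omits at most two indices,
\item a total order $\prec$ on $S$, and
\item vectors $v_i'=(p_i',q_i')\in\Z^2$ for $i\in S$,
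\end{itemize}
such that $v_i'/A_i\in\Tan(g)$ for all $i\in S$, and such that for all $i<j$ in $S$
\begin{equation}\label{eq:match}
p_iq_j=\begin{cases}p_i'q_j'&\text{if } i\prec j,\\ p_j'q_i'&\text{if } j\prec i.\end{cases}
\end{equation}
\end{Proposition}

We first need two facts about holomorphic cylinders. Our conventions on almost complex structures and on area are in Appendix~\ref{app}. A \emph{cylinder} always has one positive and one negative end.

\begin{Lemma}\label{lem:gap}
Let $f_0$, $\delta$ and $s_i$ be as in Lemma~\ref{lem:approx}. Let $u$ be a holomorphic cylinder in $\R\times Y_{f_0}$ of area less than $\delta$. If one end of $u$ is asymptotic to a simple orbit on $T_{s_i}$, then $u$ is a trivial cylinder.
\end{Lemma}

\begin{proof}
Let the other end be asymptotic to an orbit at $s=s'\in[0,1]$. By the symmetry between $z_1$ and $z_2$ we may assume that $s'\ge s_i$. Let $s\in(0,1)\smallsetminus\{s_i,s'\}$ be a regular value of $s\circ u$. The boundary of the surface $\{s\circ u\le s\}$ is compact and maps to $\R\times T_s$. Let $\sigma(s)\in\Z^2$ be its homology class. The integral of $\lambda$ over this boundary is $\langle\sigma(s),x(s)\rangle$. The class $\sigma$ is constant on each component of $(0,1)\smallsetminus\{s_i,s'\}$, and as $s$ crosses an end, $\sigma$ jumps by the class of that end, with opposite signs for the two ends. The form $u^*d\lambda$ is non-negative, so every part of $u$ has area at most that of $u$.

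For $s<s_i$ the surface $\{s\circ u\le s\}$ is compact and $\theta_1$ is defined on it. Hence $\sigma(s)=(0,k)$, and the area of this surface is $k\,x_2(s)$. Letting $s$ tend to $s_i$ and using Lemma~\ref{lem:approx}(4), we get $k=0$.

If $s'>s_i$, it follows that $\sigma=\pm v_i$ on $(s_i,s')$. By Stokes' theorem,
\[
|\langle v_i,x(s)-x(s_i)\rangle|<\delta\qquad\text{for all } s\in[s_i,s'] .
\]
So, by Lemma~\ref{lem:approx}(4), $s'$ lies in the interior of $I_i$. This is also true if $s'=s_i$.

Applying the argument of the second paragraph to the surfaces $\{s\circ u\ge s\}$, we find that $\sigma=0$ for $s>s'$ as well. Hence the two ends have the same class $v_i$. By Lemma~\ref{lem:approx}(3), $s'=s_i$. The two ends then have the same period, so $u$ has area zero and is trivial.
\end{proof}

\begin{Lemma}\label{lem:link}
Let $u_1$ and $u_2$ be holomorphic cylinders in a symplectization of $S^3$, or in a completed cobordism diffeomorphic to $\R\times S^3$. In the second case assume that their images are distinct. Let $u_j$ have positive end $\gamma_j^+$ and negative end $\gamma_j^-$. Assume that whenever $\gamma_1^\pm$ and $\gamma_2^\pm$ cover the same simple orbit, all the covers of this orbit up to the periods in question are non-degenerate. Then
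\[
L(\gamma_1^+,\gamma_2^+)\ \ge\ L(\gamma_1^-,\gamma_2^-).
\]
\end{Lemma}

\begin{proof}
A multiply covered cylinder is an unbranched cover of a somewhere injective cylinder, and $L$ is bilinear in the multiplicities. So we may assume that $u_1$ and $u_2$ are somewhere injective. Suppose that we are in a symplectization and that the images coincide. If the cylinders are trivial, equality holds. If not, we translate $u_2$ in the $\R$-direction. Thus we may assume that the images are distinct.

Truncate both cylinders far out on the ends. Their intersection number is the linking number of the two upper boundary curves minus the linking number of the two lower boundary curves. It is non-negative, by positivity of intersections. By (A3) of Appendix~\ref{app}, the first linking number is at most $L(\gamma_1^+,\gamma_2^+)$, and the second is at least $L(\gamma_1^-,\gamma_2^-)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:match}]
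Let $\delta$ be given by Lemma~\ref{lem:approx}, and put $\bar A=1+\max A_i$. By \eqref{eq:minperiod} and Lemma~\ref{lem:approx}(1), there is $a>0$ such that all the hypersurfaces used below have no closed orbits of period less than $a$. Neither $\delta$ nor $a$ depends on how close the approximations are. Fix a small $\varepsilon>0$ with
\begin{equation}\label{eq:eps}
\varepsilon\bar A<\tfrac12\min(\delta,a),\qquad \varepsilon<1 .
\end{equation}
We will let $\varepsilon$ tend to zero at the end.

\medskip\noindent\textbf{Step 1: a thin shell.}
The closure of $X_{(1+\varepsilon)f}$ is a compact subset of $X_f$. Apply Lemma~\ref{lem:approx} to $g$, with $N=0$ and $\eta<\varepsilon$, to get a smooth $g_0>g$ such that $X_{g_0}$ contains the image of this compact set under $\varphi$. Using (A4), perturb $Y_{g_0}$ slightly so that all its orbits of period at most $\bar A$ become non-degenerate. Let $Y'\subset X_f$ be the preimage of the perturbed hypersurface under $\varphi$, with the contact form $\varphi^*\lambda$.

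Now apply Lemma~\ref{lem:approx} to $f$, with $\eta<\varepsilon$, to get a smooth $f_0>f$ such that $X_{f_0}$ contains $Y'$. Put
\[
Y^+=Y_{f_0},\qquad Y^-=Y_{(1+\varepsilon)f_0},
\]
and let $W$ be the shell between them. The hypersurface $Y^-$ is a rescaled copy of $Y^+$, so the completion of $W$ is the symplectization $\R\times Y^+$. The hypersurface $Y'$ bounds a ball that contains $Y^-$. Hence it cuts $W$ into an outer part $W^+$ and an inner part $W^-$, each diffeomorphic to $[0,1]\times S^3$. Since $X_f$ is simply connected, $\lambda-\varphi^*\lambda$ is exact, so these are exact cobordisms.

Renumber the indices so that $s_1<\dots<s_N$. Let $T_i^\pm\subset Y^\pm$ be the torus at $s=s_i$, and let $A_i^\pm$ be the period of its simple orbits. Then $A_i^+=(1+\varepsilon)A_i^-$.

\medskip\noindent\textbf{Step 2: cylinders that cross the shell.}
Fix a cylindrical almost complex structure $J_0$ on $\R\times Y^+$. Let $J$ be a compatible almost complex structure that agrees with $J_0$ outside $W$. Let $\mathcal M_i(J)$ be the space of $J$-holomorphic cylinders from a simple orbit on $T_i^+$ to a simple orbit on $T_i^-$. We claim that $\mathcal M_i(J)$ is non-empty for every $J$.

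Each such cylinder has area $A_i^+-A_i^-<\varepsilon\bar A$. Consider a holomorphic building that is a limit of such cylinders, as in (A1). By Stokes' theorem each of its non-constant components has a positive end. The building has genus zero and only one positive end, so each component has exactly one positive end. If some component had no negative end, or more than one, the building would contain a plane. A plane has area at least $a$, which \eqref{eq:eps} excludes. So each level of the building is a single cylinder.

If there were a level in the symplectization of $Y^+$, the topmost one would be a non-trivial cylinder with a positive end on $T_i^+$. This contradicts Lemma~\ref{lem:gap} and \eqref{eq:eps}. In the same way, looking at the bottom level, there is no level in the symplectization of $Y^-$. Hence the union of the spaces $\mathcal M_i(J)$ over a compact family of $J$'s is compact.

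The space $\mathcal M_i(J_0)$ consists of the trivial cylinders over the simple orbits of $T_i^+$. It is a circle, it is cut out transversally, and the map that records the positive end is a diffeomorphism onto the circle of orbits. All our cylinders have a simple end, so they are somewhere injective, and they all meet the interior of $W$. By (A2), a generic path from $J_0$ to a generic $J$ gives a compact cobordism from $\mathcal M_i(J_0)$ to $\mathcal M_i(J)$. The map that records the positive end extends over this cobordism, so it has odd degree on $\mathcal M_i(J)$. Hence $\mathcal M_i(J)\ne\varnothing$ for generic $J$, and by compactness for every $J$.

\medskip\noindent\textbf{Step 3: stretching the neck.}
Choose a sequence of almost complex structures that stretches the neck along $Y'$. For each of them and each $i$, choose a cylinder as in Step 2. Pass to a subsequence so that, for every $i$, the cylinders converge to a building. The arguments of Step 2 apply to these buildings. So the $i$th building is a chain that consists of
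\begin{itemize}
\item a cylinder in the completion of $W^+$, from an orbit $\gamma_i^+$ on $T_i^+$ to an orbit $\beta_i$ on $Y'$;
\item finitely many cylinders in $\R\times Y'$, possibly none, that lead from $\beta_i$ to an orbit $\tilde\beta_i$;
\item a cylinder in the completion of $W^-$, from $\tilde\beta_i$ to an orbit $\gamma_i^-$ on $T_i^-$.
\end{itemize}
Areas are non-negative, so the period of $\beta_i$ lies in $[A_i^-,A_i^+]$.

Let $i<j$. The two cylinders in $W^+$ have distinct images, because their positive ends lie on different tori. The same holds in $W^-$, because of the negative ends. We apply Lemma~\ref{lem:link} to these two pairs. In $\R\times Y'$ we apply it one level at a time, pairing each cylinder of one building with a trivial cylinder for the other. With \eqref{eq:link}, this gives
\[
p_iq_j=L(\gamma_i^+,\gamma_j^+)\ \ge\ L(\beta_i,\beta_j)\ \ge\ L(\tilde\beta_i,\tilde\beta_j)\ \ge\ L(\gamma_i^-,\gamma_j^-)=p_iq_j .
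\]
Therefore
\begin{equation}\label{eq:Lequal}
L(\beta_i,\beta_j)=p_iq_j\qquad\text{for all } i<j .
\end{equation}

\medskip\noindent\textbf{Step 4: reading off the tangents.}
The axis orbits of $Y'$ have irrational rotation numbers. By \eqref{eq:Lequal}, at most one of the $\beta_i$ covers each of them. Let $S$ be the set of the remaining indices. By (A4), for $i\in S$ the orbit $\beta_i$ corresponds to an orbit on a torus $T_{s_i'}$ of $Y_{g_0}$. Let $v_i'=(p_i',q_i')$ be its class. Choose a total order $\prec$ on $S$ such that $i\prec j$ implies $s_i'\le s_j'$.

If the perturbation in Step 1 is small enough, then \eqref{eq:link} and (A4) give $|L(\beta_i,\beta_j)-p_i'q_j'|<1$ whenever $i\prec j$. Both numbers are integers, by \eqref{eq:Lequal}, so they are equal. This proves \eqref{eq:match}.

The vector $v_i'$ is the product of $\nu_{g_0}(s_i')$ with a number that tends to $A_i$ as $\varepsilon\to0$. Also $\nu_{g_0}(s_i')$ lies within $\varepsilon$ of the compact set $\Tan(g)$. So the integer vectors $v_i'$ stay bounded. Choose a sequence $\varepsilon\to0$ along which the numbering, the set $S$, the order $\prec$ and the vectors $v_i'$ are all constant. In the limit, $v_i'/A_i\in\Tan(g)$.
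\end{proof}

\section{Recovering the moment image}\label{sec:recover}

In this section $f$ and $g$ are piecewise regular, and $X_f$ is symplectomorphic to $X_g$. Let $G$ be the group of order four that consists of the maps $(p,q)\mapsto\pm(p,q)$ and $(p,q)\mapsto\pm(q,p)$.

\begin{Lemma}\label{lem:tau}
There is $\tau\in G$ such that $\tau\nu\in\Tan(g)$ for every tangent $\nu$ that belongs to a bend of $f$.
\end{Lemma}

\begin{proof}
Suppose not. The set $\Tan(g)$ is closed, and we may shrink the interval of slopes of a bend. So for each $\tau\in G$ there is a bend $B_\tau$ such that $\tau\nu\notin\Tan(g)$ for \emph{all} $\nu$ that belong to $B_\tau$.

Quotients of large primes are dense in $(0,\infty)$. By Lemma~\ref{lem:bend}(1), we can therefore choose seven rational normals $v_i=(p_i,q_i)$ in each of the four bends, such that the $56$ numbers $|p_i|$ and $|q_i|$ are distinct primes. Apply Proposition~\ref{prop:match} to these $28$ vectors.

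Fix one of the four bends. At least five of its indices lie in $S$. Every sequence of five distinct numbers has a monotone subsequence of length three. So among these indices there are $i<j<k$ with $i\prec j\prec k$ or $k\prec j\prec i$. In the first case \eqref{eq:match} reads
\[
p_i'q_j'=p_iq_j,\qquad p_i'q_k'=p_iq_k,\qquad p_j'q_k'=p_jq_k .
\]
Hence there is a non-zero rational number $t$ with
\[
p_i'=tp_i,\qquad p_j'=tp_j,\qquad q_j'=q_j/t,\qquad q_k'=q_k/t .
\]
Since $p_i$ and $p_j$ are coprime, $t$ is an integer. Since $q_j$ and $q_k$ are coprime, $1/t$ is an integer. So $v_j'=\pm(p_j,q_j)$. In the second case the same argument, with $p'$ and $q'$ exchanged, gives $v_j'=\pm(q_j,p_j)$.

Thus each of the four bends has an index $j\in S$ with $v_j'=\tau_jv_j$ for some $\tau_j\in G$. We claim that these four elements of $G$ are equal. Let $j<l$ be two of the four indices. By \eqref{eq:match}, $p_jq_l$ equals $p_j'q_l'$ or $p_l'q_j'$. If exactly one of $\tau_j$ and $\tau_l$ exchanges the coordinates, these two numbers are $\pm p_jp_l$ and $\pm q_jq_l$, in some order. If $\tau_j=-\tau_l$, they are $-p_jq_l$ and $-p_lq_j$. None of these equals $p_jq_l$, because the primes are distinct. This proves the claim.

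Let $\tau$ be the common value, and let $j$ be the index found in $B_\tau$. Then $v_j/A_j$ belongs to $B_\tau$, and $\tau(v_j/A_j)=v_j'/A_j\in\Tan(g)$. This contradicts the choice of $B_\tau$.
\end{proof}

Let $\cK(f)\subset[0,1]\times\R^2$ be the closure of the set of triples $\big(s(m),f(s(m)),m\big)$, where we take all the bends of $f$ and all the slopes $m$ for which the contact point $s(m)$ is unique. The set $\cK(f^*)$ is the image of $\cK(f)$ under the involution $(s,y,m)\mapsto(1-s,y,-m)$.

\begin{Lemma}\label{lem:K}
We have $\cK(f)\subset\cK(g)$ or $\cK(f)\subset\cK(g^*)$.
\end{Lemma}

\begin{proof}
Exchanging the coordinates takes $\Tan(g)$ to $\Tan(g^*)$. So, replacing $g$ by $g^*$ if necessary, we may assume that the map $\tau$ of Lemma~\ref{lem:tau} is multiplication by a sign $e=\pm1$.

Fix a bend $(I,\Sigma)$ of $f$, with function $c(m)$. Let $c_1,c_2,\dots$ be the functions of the countably many bends of $g$ given by Lemma~\ref{lem:bend}(3). For almost every $m\in\Sigma$ there is $k$ with
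\[
e\,c(m)=c_k(em).
\]
Two Lipschitz functions have the same derivative at almost every point of the set where they agree. So for almost every $m$ there is $k$ for which this equation holds together with $c'(m)=c_k'(em)$. By Lemma~\ref{lem:bend}(1), the two contact points are then the same point $s$, and
\[
g(s)=c_k(em)+ems=e\,\big(c(m)+ms\big)=e\,f(s).
\]
As $f$ and $g$ are positive, $e=1$. Hence $\big(s(m),f(s(m)),m\big)\in\cK(g)$ for almost every $m\in\Sigma$. The contact point is a monotone function of $m$, and it is continuous wherever it is unique. So the same holds for every $m$ with a unique contact point. Taking the closure proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Exchanging $z_1$ and $z_2$ is a symplectomorphism from $X_f$ to $X_{f^*}$. Conversely, suppose that $X_f$ and $X_g$ are symplectomorphic. By Lemma~\ref{lem:K} we may assume that $\cK(f)\subset\cK(g)$. By the same lemma, with the roles reversed, $\cK(g)$ is contained in $\cK(f)$ or in $\cK(f^*)$. In the second case $\cK(f)\subset\cK(f^*)$, and applying the involution gives $\cK(f)=\cK(f^*)$. So in both cases
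\[
\cK(f)=\cK(g).
\]
Let $K\subset[0,1]$ be the projection of this set to the first coordinate. The functions $f$ and $g$ agree on $K$. By Lemma~\ref{lem:bend}(2), both are affine on each component of the complement of $K$.

If $K$ is empty, then $X_f$ and $X_g$ are ellipsoids, and the theorem is the classification of ellipsoids \cite{FHW}. Otherwise put $b_0=\min K$ and $b_1=\max K$. Then $f=g$ on $[b_0,b_1]$. It remains to compare the slopes on the two end intervals.

Suppose that $b_0>0$. The set of $m$ with $(b_0,f(b_0),m)\in\cK(f)$ is the closed interval whose ends are the two one-sided derivatives of $f$ at $b_0$. The same is true for $g$. So $f$ and $g$ have the same unordered pair of one-sided derivatives at $b_0$. If $b_0<b_1$, their right derivatives agree, and hence so do their left derivatives. Thus $f=g$ on $[0,b_0]$. The same argument applies on $[b_1,1]$.

Finally, suppose that $b_0=b_1$. Then each of $f$ and $g$ is either the maximum or the minimum of the same two distinct affine functions. These two choices give domains of different volumes, so again $f=g$.
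\end{proof}

\section{Higher dimensions}\label{sec:high}

Let $n\ge3$, and put
\[
t=x_1+x_2,\qquad r=x_3+\dots+x_n .
\]
The group $U(2)$, acting on $(z_1,z_2)$, preserves $t$ and $r$. We start from the $U(2)$-invariant domain $X=\{t^2+r^2<1\}$ and make infinitely many small dents in it, over disjoint regions of the $(t,r)$-plane. Each dent can be turned over independently of the others.

\begin{proof}[Proof of Theorem~\ref{thm:high}]
Let $Q=\{(t,r):t,r\ge0,\ t^2+r^2<1\}$. Choose distinct unit vectors $w_1,w_2,\dots$ in the open positive quadrant that converge to a unit vector different from all of them. Choose numbers $\delta_k\in(0,1/4)$ that tend to zero and are so small that the caps
\[
C_k=\{y\in\overline Q:\ \langle w_k,y\rangle\ge1-2\delta_k\}
\]
are pairwise disjoint. Let $\psi\colon\R\to\R$ be a smooth convex function that vanishes on $(-\infty,0]$ and is strictly increasing on $[0,\infty)$. For $\sigma\in\{1,2\}^{\mathbb N}$ define
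\[
G_\sigma(x)=t^2+r^2+\sum_{k\ge1}2^{-k}\,\psi\big(\langle w_k,(t,r)\rangle+\delta_kx_{\sigma_k}-1+\delta_k\big),
\qquad X_\sigma=\{G_\sigma\circ\mu<1\}\subset X .
\]
On $X$ we have $x_1,x_2<1$. So on $X$ the $k$th term vanishes unless $(t,r)\in C_k$.

(1) The series converges with all its derivatives on compact sets. The function $G_\sigma$ is convex, it is non-decreasing in each variable on the orthant, and $G_\sigma(0)=0$. So $G_\sigma\circ\mu$ is a smooth convex function on $\C^n$ with minimum $0$. Hence $X_\sigma$ is convex and has smooth boundary.

(2) Fix $\sigma$ and $\sigma'$. The sets $C_k\cap Q$ are disjoint and closed in $Q$. They form a locally finite family in $Q$, because the caps shrink to a point of the unit circle. So there is a smooth function $\chi$ on $Q$ that equals $1$ near $C_k\cap Q$ when $\sigma_k\ne\sigma_k'$, and equals $0$ near $C_k\cap Q$ when $\sigma_k=\sigma_k'$.

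The time-one flow of the Hamiltonian $H=\frac\pi4|z_1-z_2|^2$ exchanges $z_1$ and $z_2$. The Hamiltonian $\chi(t,r)H$ on $X$ Poisson commutes with $t$ and $r$. The joint level sets of $t$ and $r$ are compact, so its flow is complete. Let $\Phi\colon X\to X$ be its time-one map. This is a symplectomorphism that preserves each joint level set.

Over $C_k$, the map $\Phi$ exchanges $z_1$ and $z_2$ if $\sigma_k\ne\sigma_k'$, and it is the identity otherwise. In either case $G_{\sigma'}\circ\mu\circ\Phi=G_\sigma\circ\mu$ there. Over a point of $Q$ outside all the caps, both $X_\sigma$ and $X_{\sigma'}$ contain the whole level set. Hence $\Phi(X_\sigma)=X_{\sigma'}$.

(3) Fix $k$, and consider points with $(t,r)=\rho w_k$ and $1-2\delta_k\le\rho\le1$. At these points
\[
G_\sigma=\rho^2+2^{-k}\psi\big(\rho-1+\delta_k+\delta_kx_{\sigma_k}\big).
\]
When $x_1=x_2$, this is less than $1$ for $\rho=1-2\delta_k$ and greater than $1$ for $\rho=1$. Choose $\rho<1$ for which it equals $1$. The argument of $\psi$ is then positive. So, for this $\rho$, a point lies in the moment image of $X_\sigma$ if and only if $x_{\sigma_k}<t/2$. Thus the moment image determines $\sigma_k$, for every $k$.

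There are only finitely many permutations of the coordinates. So the moment images fall into a continuum of equivalence classes, which proves the last assertion of the theorem.
\end{proof}

\appendix

\section{Background on holomorphic curves}\label{app}

An almost complex structure on the symplectization $\R\times Y$ of a contact manifold $(Y,\lambda)$ is \emph{cylindrical} if it is $\R$-invariant, sends the generator of translations to the Reeb field, and restricts to a $d\lambda$-compatible complex structure on $\ker\lambda$. On the completion of an exact symplectic cobordism $W$ we use almost complex structures that are compatible on $W$ and cylindrical on the ends. All holomorphic curves have finite energy and are asymptotic to closed Reeb orbits at their punctures.

The \emph{area} of a curve in a symplectization is the integral of $d\lambda$. In a completed cobordism it is the integral of the symplectic form over the part in $W$, plus the integrals of $d\lambda$ over the parts in the ends. The integrands are non-negative. By Stokes' theorem, the area is the sum of the periods of the positive ends minus the sum of the periods of the negative ends. In a symplectization, a somewhere injective curve of area zero is a \emph{trivial cylinder} $\R\times\gamma$.

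We use the following four results.

\medskip\noindent\textbf{(A1) Compactness} \cite{BEHWZ}. Consider a sequence of holomorphic cylinders in a completed exact cobordism, whose positive ends have period at most $\bar A$. Suppose that the almost complex structures converge, or that they stretch the neck along a separating hypersurface of contact type. Suppose that, on all the contact manifolds involved, the orbits of period at most $\bar A$ are non-degenerate or Morse--Bott. Then a subsequence converges to a holomorphic building of genus zero with one positive and one negative end. No symplectization level of the building consists only of trivial cylinders, and the areas of the levels add up to the limit of the areas.

\medskip\noindent\textbf{(A2) Transversality} \cite{Bo,We}. Fix the almost complex structure on the ends of a completed cobordism $W$. Consider somewhere injective curves that meet the interior of $W$, with ends that are free to move in Morse--Bott families of orbits. For a generic almost complex structure these curves are Fredholm regular. For a generic path between two regular structures, the parametrized moduli space is a manifold with boundary, on which the asymptotic orbits depend smoothly. In dimension four, the trivial cylinder over a simple orbit in a Morse--Bott circle of orbits, with both ends free, is regular and has index one.

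\medskip\noindent\textbf{(A3) Linking of ends} \cite[\S5]{Hnotes}, \cite{Si}. Consider two ends, both positive or both negative, of holomorphic curves with distinct images. Suppose that they are asymptotic to orbits $\gamma$ and $\gamma'$ in $S^3$. Far out, they meet each slice $\{\mathrm{const}\}\times S^3$ in disjoint loops $\zeta$ and $\zeta'$. If $\gamma$ and $\gamma'$ cover different simple orbits, then $\lk(\zeta,\zeta')=L(\gamma,\gamma')$. If they are non-degenerate covers, of multiplicities $d$ and $d'$, of a simple orbit with rotation number $\vartheta$, then
\begin{align*}
\lk(\zeta,\zeta')&\le\max\big(d\lfloor d'\vartheta\rfloor,\ d'\lfloor d\vartheta\rfloor\big)\le L(\gamma,\gamma')&&\text{at positive ends,}\\
\lk(\zeta,\zeta')&\ge\min\big(d\lceil d'\vartheta\rceil,\ d'\lceil d\vartheta\rceil\big)\ge L(\gamma,\gamma')&&\text{at negative ends.}
\end{align*}
These bounds include the case in which one of the curves is a trivial cylinder.

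\medskip\noindent\textbf{(A4) Perturbing Morse--Bott tori} \cite{Bo}. Let $Y_{g_0}$ satisfy Lemma~\ref{lem:approx}(2), and let $\bar A>0$. Then the contact form has arbitrarily $C^\infty$-small perturbations, supported away from the axis orbits, with the following property. All orbits of period at most $\bar A$ are non-degenerate, and each of them covers either an axis orbit or one of two chosen orbits on a Morse--Bott torus of $Y_{g_0}$. The periods and rotation numbers of these orbits tend to the original ones as the perturbation tends to zero. The perturbed form is the restriction of $\lambda$ to a nearby star-shaped hypersurface, identified with $Y_{g_0}$ by radial projection.

\begin{thebibliography}{99}

\bibitem{ABM} Abreu M., Borman M.S., McDuff D., Displacing Lagrangian toric fibers by extended probes, \emph{Algebr. Geom. Topol.} \textbf{14} (2014), 687--752.

\bibitem{AM} Alves M.R.R., Meiwes M., Braid stability and the Hofer metric, \emph{Ann. H. Lebesgue} \textbf{7} (2024).

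\bibitem{Bo} Bourgeois F., A Morse--Bott approach to contact homology, Ph.D. Thesis, Stanford University, 2002.

\bibitem{BEHWZ} Bourgeois F., Eliashberg Y., Hofer H., Wysocki K., Zehnder E., Compactness results in symplectic field theory, \emph{Geom. Topol.} \textbf{7} (2003), 799--888.

\bibitem{Br} Brendel J., Hamiltonian classification of toric fibres and symmetric probes, \emph{Algebr. Geom. Topol.} \textbf{25} (2025).

\bibitem{CFHW} Cieliebak K., Floer A., Hofer H., Wysocki K., Applications of symplectic homology II: Stability of the action spectrum, \emph{Math. Z.} \textbf{223} (1996), 27--45.

\bibitem{CGHHL} Cristofaro-Gardiner D., Hryniewicz U., Hutchings M., Liu H., Contact three-manifolds with exactly two simple Reeb orbits, \emph{Geom. Topol.} \textbf{27} (2023), 3801--3831.

\bibitem{De} Delzant T., Hamiltoniens p\'eriodiques et images convexes de l'application moment, \emph{Bull. Soc. Math. France} \textbf{116} (1988), 315--339.

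\bibitem{EH} Eliashberg Y., Hofer H., Unseen symplectic boundaries, in Manifolds and Geometry (Pisa, 1993), Cambridge University Press, 1996, 178--189.

\bibitem{FHW} Floer A., Hofer H., Wysocki K., Applications of symplectic homology I, \emph{Math. Z.} \textbf{217} (1994), 577--606.

\bibitem{Hnotes} Hutchings M., Lecture notes on embedded contact homology, in Contact and Symplectic Topology, \emph{Bolyai Soc. Math. Stud.}, Vol.~26, 2014, 389--484.

\bibitem{Hbr} Hutchings M., Braid stability for periodic orbits of area-preserving surface diffeomorphisms, preprint, 2023.

\bibitem{Hgen} Hutchings M., preprint on symplectomorphisms of generic open toric domains in $\R^4$ (quoted from memory).

\bibitem{HS} Hutchings M., Sullivan M., Rounding corners of polygons and the embedded contact homology of $T^3$, \emph{Geom. Topol.} \textbf{10} (2006), 169--266.

\bibitem{KKP} Karshon Y., Kessler L., Pinsonnault M., A compact symplectic four-manifold admits only finitely many inequivalent toric actions, \emph{J. Symplectic Geom.} \textbf{5} (2007), 139--166.

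\bibitem{KL} Karshon Y., Lerman E., Non-compact symplectic toric manifolds, \emph{SIGMA} \textbf{11} (2015), 055, arXiv:0907.2891.

\bibitem{McD} McDuff D., The topology of toric symplectic manifolds, \emph{Geom. Topol.} \textbf{15} (2011), 145--190, arXiv:1004.3227.

\bibitem{Si} Siefring R., Relative asymptotic behavior of pseudoholomorphic half-cylinders, \emph{Comm. Pure Appl. Math.} \textbf{61} (2008), 1631--1684.

\bibitem{Sik} Sikorav J.-C., Rigidit\'e symplectique dans le cotangent de $T^n$, \emph{Duke Math. J.} \textbf{59} (1989), 759--763.

\bibitem{Su} Sunada T., Holomorphic equivalence problem for bounded Reinhardt domains, \emph{Math. Ann.} \textbf{235} (1978), 111--128.

\bibitem{We} Wendl C., Automatic transversality and orbifolds of punctured holomorphic curves in dimension four, \emph{Comment. Math. Helv.} \textbf{85} (2010), 347--407.

\end{thebibliography}

\end{document}
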